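\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{notation}[proposition]{Notation}
\newtheorem{example}[proposition]{Example}

\renewcommand{\k}{\mathbf{k}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
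\DeclareMathOperator{\dv}{div}

\title[Abelian quotients of automorphism groups]{On abelian quotients of automorphism groups of affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Every abelian variety is a continuous quotient of the connected automorphism group of some smooth rational affine variety. It follows that the algebraic subgroups of such a group need not generate a dense subgroup, and that Shafarevich's Lie algebra criterion for topological simplicity is false.
\end{abstract}
\maketitle

\section{Introduction}
All varieties in this text are irreducible and defined over an algebraically closed field $\k$ of characteristic zero. The automorphism group $\Aut(X)$ of an affine variety $X$ is an ind-group, a notion due to Shafarevich \cite{Sha66}, \cite{Sha81} and developed in \cite{FK18} (see \S\ref{SubSec:Topology}). It thus has a Zariski topology, a neutral component $\Aut^\circ(X)$ and a Lie algebra.

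The best understood part of $\Aut^\circ(X)$ is the normal subgroup $\Aut_{\alg}(X)$ generated by the connected algebraic subgroups, all of which are linear. The relation between the two groups is studied in \cite{PR23} and \cite{Per26} for varieties with few actions of the additive group. They can be different: Blanc and Dubouloz \cite{BD15} constructed affine surfaces for which $\Aut(X)/\Aut_{\alg}(X)$ contains a free group of uncountable rank. That result concerns the abstract group, and leaves open the basic question on the ind-group: is $\Aut_{\alg}(X)$ always \emph{dense} in $\Aut^\circ(X)$? For $X=\A^n$ it is, as one sees by degenerating an automorphism to its linear part. We show that the answer is negative, already for an open subset of $\A^4$.

\begin{theorem}\label{Thm:Cylinder}
Let $p\in \k[x]$ be a polynomial of odd degree $\ge 3$ without multiple roots, and let $J$ be the Jacobian variety of the curve $y^2=p(x)$. For $n\ge 4$, let
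$$X=\{(x,y,z_1,\dots,z_{n-2})\in \A^n\mid y^2\not=p(x)\}.$$
There is a continuous surjective group homomorphism $\Aut^\circ(X)\to J$ whose kernel contains $\overline{\Aut_{\alg}(X)}$. If $n\ge 6$, it induces an isomorphism
$$\Aut^\circ(X)/\overline{\Aut_{\alg}(X)}\simeq J.$$
\end{theorem}

An affine ind-group can thus behave like a non-affine algebraic group in Chevalley's structure theorem. Note that $X$ is rational, so the quotient does not come from an action on an Albanese variety.

A second question is whether the Lie algebra controls the closed normal subgroups. Shafarevich stated that a closed subgroup of a connected ind-group with the same Lie algebra is the whole group. He used this in \cite{Sha81} to pass from the simplicity of a Lie algebra to the topological simplicity of the group, namely the group of automorphisms of $\A^n$ of Jacobian $1$. Furter and Kraft \cite{FK18} disproved the general statement, using the tame automorphisms of $\A^3$ that fix a variable, and the simplicity for $n=2$ was later proved by other means \cite{Bla24}. The subgroup of Furter and Kraft is however not normal, so their example does not decide the case that Shafarevich's argument needs, nor the simplicity criterion itself. To our knowledge both have remained open. The next result shows that they are false.

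\begin{theorem}\label{Thm:Flexible}
For each abelian variety $A$, there is a smooth affine hypersurface $W$, which is rational, factorial and flexible, and a nowhere vanishing volume form $\omega$ on $W$, such that the connected group $G=\Aut(W,\omega)^\circ$ has the following properties.
\begin{enumerate}[$(1)$]
\item The Lie algebra of $G$ is simple. It is equal to the Lie algebra of the closed connected normal subgroup $\overline{\SAut(W)}\subset G$.
\item There is a continuous homomorphism $\Aut^\circ(W)\to A$, trivial on $\overline{\Aut_{\alg}(W)}$, whose restriction to $G$ is surjective.
\end{enumerate}
In particular, if $A\not=0$ then $\overline{\SAut(W)}\not=G$, and $G$ is not topologically simple.
\end{theorem}

Here $\Aut(W,\omega)$ is the group of automorphisms that preserve $\omega$, and $\SAut(W)$ is the subgroup generated by the $\Ga$-actions. Flexibility (Definition~\ref{Def:Flexible}) implies that $\SAut(W)$ acts $r$-transitively on $W$ for each $r$ \cite{AFKKZ13}.

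Both homomorphisms come from the Jacobian matrix. Our varieties are bundles of affine spaces over the complement of a curve $C$ in an affine space. The way in which the Jacobian matrix of an automorphism degenerates along $C$ defines a line bundle on $C$. Testing an automorphism by its Jacobian matrix modulo elementary matrices is a classical idea (see for instance \cite{Wri78}). The point here is that the line bundle varies algebraically in smooth families (Proposition~\ref{Prop:Chi}), which makes it a continuous homomorphism (Proposition~\ref{Prop:Rigidity}), although not a morphism of ind-varieties (Remark~\ref{Rem:NotMorphism}). We do not know whether $\Aut_{\alg}(X)$ is dense in $\Aut^\circ(X)$ for all smooth $X$ of dimension $2$ or $3$.

\bigskip

It is instructive to compare with the Cremona group $\Bir(\p^n)$, which contains the groups of Theorem~\ref{Thm:Cylinder}. Over the complex numbers and for $n\ge 4$, it is not generated by its algebraic subgroups \cite{LS24}. It is however topologically simple \cite{BZ18}, so these subgroups generate a dense subgroup, and no homomorphism as above exists on $\Bir(\p^n)$.

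\section{Families of automorphisms and maps to abelian varieties}
\subsection{The topology on $\Aut(X)$}\label{SubSec:Topology}
In this section, $X$ is an affine variety.

\begin{definition}\label{Def:Morphism}
Let $T$ be a variety. A map $\rho\colon T\to \Aut(X)$ is a \emph{morphism} if the map $X\times T\to X$, $(x,t)\mapsto \rho(t)(x)$, is a morphism of varieties.
\end{definition}

By \cite[Theorem 5.1.1]{FK18}, $\Aut(X)$ is an affine ind-group. It is an increasing union of affine algebraic sets $V_1\subset V_2\subset\cdots$, each closed in the next, and the morphisms of Definition~\ref{Def:Morphism} are the morphisms from $T$ to some $V_d$. A subset is closed if it meets each $V_d$ in a closed set. An \emph{algebraic subgroup} is a closed subgroup contained in some $V_d$, and is thus a linear algebraic group.

Translations and inversion are homeomorphisms, so the closure of a (normal) subgroup is a (normal) subgroup. If $G\subset \Aut(X)$ is a closed subgroup, its neutral component $G^\circ$ is closed. Every finite subset of $G^\circ$ lies in an irreducible closed subset of some $G^\circ\cap V_d$ that contains the identity (see \cite[Proposition 2.2.1]{FK18} and \cite[Lemma 2.1]{CKRS26}).

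\subsection{Weakly regular maps}
\begin{definition}
Let $A$ be an abelian variety. A map $\chi\colon \Aut(X)\to A$ is \emph{weakly regular} if $\chi\circ\rho\colon T\to A$ is a morphism for each \emph{smooth} variety $T$ and each morphism $\rho\colon T\to \Aut(X)$.
\end{definition}

We will use the following form of the rigidity lemma, in which $T$ need not be complete \cite[Theorem 3.4]{Mil86a}: if $T$ is a smooth variety and $t_0\in T$, a morphism $T\times T\to A$ that vanishes on $T\times\{t_0\}$ and on $\{t_0\}\times T$ is zero.

\begin{proposition}\label{Prop:Rigidity}
Let $\chi\colon \Aut(X)\to A$ be a weakly regular map with $\chi(\id)=0$.
\begin{enumerate}[$(1)$]
\item The map $\chi$ is continuous.
\item Its restriction to $\Aut^\circ(X)$ is a group homomorphism.
\item It vanishes on $\overline{\Aut_{\alg}(X)}$.
\end{enumerate}
\end{proposition}
\begin{proof}
$(1)$ Let $F\subset A$ be closed, let $V$ be an irreducible component of some $V_d$, and let $\pi\colon T\to V$ be a resolution of singularities. The set $(\chi\circ\pi)^{-1}(F)$ is closed in $T$. As $\pi$ is proper and surjective, its image $\chi^{-1}(F)\cap V$ is closed in $V$.

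$(2)$ Let $f,g\in \Aut^\circ(X)$. Choose an irreducible closed subset $V$ of some $V_d$ that contains $f$, $g$ and $\id$, a resolution $\pi\colon T\to V$, and a point $t_0\in\pi^{-1}(\id)$. The map
$$T\times T\to A,\qquad (t,t')\mapsto \chi(\pi(t)\circ\pi(t'))-\chi(\pi(t))-\chi(\pi(t'))$$
is a morphism, since $T\times T$ is smooth. It vanishes when $t=t_0$ or $t'=t_0$, and is therefore zero. This gives $\chi(f\circ g)=\chi(f)+\chi(g)$.

$(3)$ A connected linear algebraic group is a smooth rational variety, so each morphism from it to $A$ is constant. Hence $\chi$ vanishes on all connected algebraic subgroups, and we conclude by $(2)$ and $(1)$.
\end{proof}

\subsection{Vector fields}
Let $G\subset \Aut(X)$ be a closed subgroup. Its Lie algebra is the union of the tangent spaces of the sets $G\cap V_d$ at the identity. A tangent vector is a $\k[\varepsilon]$-point, $\varepsilon^2=0$, and acts on $\OO(X)[\varepsilon]$ as $\id+\varepsilon\xi$ for some vector field $\xi$. Up to the sign of the bracket, this identifies $\Lie G$ with a Lie algebra of vector fields on $X$ \cite{FK18}. The $\Ga$-actions on $X$ correspond to the locally nilpotent vector fields, and such a field lies in $\Lie G$ when its flow lies in $G$.

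\begin{definition}[\cite{AFKKZ13}]\label{Def:Flexible}
A smooth affine variety is \emph{flexible} if its tangent space at each point is spanned by the values of locally nilpotent vector fields.
\end{definition}

The next lemma is well known (compare \cite{And90}). We write $\partial_i=\partial/\partial z_i$.

\begin{lemma}\label{Lem:Vertical}
Let $R$ be a commutative $\k$-algebra and let $N\ge 2$. Each derivation $\sum g_i\partial_i$ of $R[z_1,\dots,z_N]$ with $\sum \partial_i(g_i)=0$ is a sum of locally nilpotent $R$-derivations.
\end{lemma}
\begin{proof}
Fix $i\ge 2$. For a polynomial $h$, the derivation $\xi_h=\partial_1(h)\partial_i-\partial_i(h)\partial_1$ has divergence zero. The polynomial $h$ is a sum of terms $\varphi\cdot(z_1+\lambda z_i)^d$, where $\lambda\in\k$ and $\varphi$ involves neither $z_1$ nor $z_i$. For $d\ge 1$ such a term contributes $d\varphi\cdot(z_1+\lambda z_i)^{d-1}(\partial_i-\lambda\partial_1)$ to $\xi_h$, which is locally nilpotent. So $\xi_h$ is a sum of locally nilpotent $R$-derivations.

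For each $i\ge 2$, choose $h$ with $\partial_1(h)=g_i$ and subtract $\xi_h$. What remains is a derivation $g\partial_1$ with $\partial_1(g)=0$, and it is locally nilpotent.
\end{proof}

\section{The class of the Jacobian matrix}
\subsection{Line bundles associated to invertible matrices}
We say that a morphism is an \emph{affine bundle} if it is locally trivial for the Zariski topology, with an affine space as fibre. We need three facts on the groups $K_0$ and $K_1$ of smooth varieties.

\begin{enumerate}[(K1)]
\item If $V'\to V$ is an affine bundle over a smooth variety, the pull-back $K_i(V)\to K_i(V')$ is an isomorphism \cite[\S7, Proposition 4.1]{Qui73}.
\item If $\iota\colon Z\hookrightarrow V$ is a closed embedding of smooth varieties, there is an exact localisation sequence \cite[\S7, Proposition 3.2]{Qui73}
$$K_1(V)\longrightarrow K_1(V\setminus Z)\stackrel{\partial}{\longrightarrow} K_0(Z)\stackrel{\iota_*}{\longrightarrow} K_0(V).$$
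\item If $V$ is affine, $K_1(V)$ is the quotient of $\bigcup_N\GL_N(\OO(V))$ by the subgroup generated by the elementary matrices. Suppose moreover that $Z$ is a principal divisor, and let $M$ be a square matrix over $\OO(V)$, invertible on $V\setminus Z$, whose cokernel is an $\OO(Z)$-module. With the usual choice of sign, $\partial[M]$ is the class of this cokernel \cite[III.3 and V.6]{Wei13}.
\end{enumerate}

\begin{notation}\label{Not:Curve}
Let $\overline{C}$ be a smooth projective curve of genus $\ge 1$, let $\infty\in\overline{C}$, and let $C=\overline{C}\setminus\{\infty\}$. Restriction of line bundles identifies the Jacobian variety $J=\Pic^0(\overline{C})$ with $\Pic(C)$. For $t\in C$, we write $[t]\in J$ for the class of $\OO_C(t)$. For each $t_0\in C$, the elements $[t]-[t_0]$ generate $J$.

We fix a closed embedding $C\subset \A^m$, $m\ge 2$, and write $U=\A^m\setminus C$.
\end{notation}

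\begin{definition}
Let $X\to U$ be an affine bundle and let $T$ be a smooth variety. We denote by $\delta_T$ the composition
$$K_1(X\times T)\simeq K_1(U\times T)\stackrel{\partial}{\longrightarrow}K_0(C\times T)\stackrel{\det}{\longrightarrow}\Pic(C\times T).$$
When $T$ is a point, this is a homomorphism $\delta\colon K_1(X)\to J$.
\end{definition}

The homomorphism $\delta$ is unchanged by pull-back to an affine bundle $X\times\A^N\to U$. It vanishes on the classes of constants, since these come from $K_1(\A^m)$. For $\alpha\in K_1(X\times T)$ and $t\in T$, we write $\alpha_t\in K_1(X)$ for the restriction to $X\times\{t\}$.

\begin{lemma}\label{Lem:Family}
Let $T$ be a smooth variety and let $\alpha\in K_1(X\times T)$. For each $t\in T$, the class $\delta(\alpha_t)$ is the restriction of $\delta_T(\alpha)$ to $C\times\{t\}$. The map $T\to J$, $t\mapsto\delta(\alpha_t)$, is a morphism.
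\end{lemma}
\begin{proof}
The isomorphisms of (K1) and the determinant commute with restriction to the fibre over $t$. We check the same for $\partial$. This map is the composition of the boundary map
$$K_1(U\times T)\to K_0(\A^m\times T\text{ on }C\times T)$$
to $K$-theory with supports, which commutes with all pull-backs \cite[Theorem 7.4]{TT90}, with the inverse of the d\'evissage isomorphism
$$\iota_*\colon K_0(C\times T)\to K_0(\A^m\times T\text{ on }C\times T).$$
As $C\times T$ is flat over $T$, the subvarieties $C\times T$ and $\A^m\times\{t\}$ of $\A^m\times T$ are Tor-independent. So $\iota_*$ commutes with restriction to the fibre \cite[Proposition 3.18]{TT90}. This proves the first assertion.

Since $\overline{C}\times T$ is smooth, the line bundle $\delta_T(\alpha)$ extends to $\overline{C}\times T$. After twisting by a multiple of $\{\infty\}\times T$, the extension has degree zero on all fibres. It then defines a morphism $T\to\Pic^0(\overline{C})$, whose value at $t$ is $\delta(\alpha_t)$.
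\end{proof}

\begin{lemma}\label{Lem:Universal}
There is a class $\alpha\in K_1(X\times C)$ such that $\delta(\alpha_t)=[t]$ for each $t\in C$.
\end{lemma}
\begin{proof}
Let $\Delta\subset C\times C$ be the diagonal, and choose $u\in U$. By (K1), restriction to $\{u\}\times C$ is an isomorphism $K_0(\A^m\times C)\to K_0(C)$. It sends $\iota_*[\OO_\Delta]$ to zero, because $\{u\}\times C$ is disjoint from $C\times C$. Hence $\iota_*[\OO_\Delta]=0$, and by (K2) the class $[\OO_\Delta]$ is the boundary of some $\alpha\in K_1(U\times C)\simeq K_1(X\times C)$. We have $\delta_C(\alpha)=\det[\OO_\Delta]=\OO(\Delta)$, and Lemma~\ref{Lem:Family} gives the result.
\end{proof}

\subsection{Jacobian matrices}\label{SubSec:Jacobian}
Let $X_0\to U$ be an affine bundle such that $X_0$ is affine and $\Omega^1_{X_0}$ is free, and let $X=X_0\times\A^N$. We complete a basis of $\Omega^1_{X_0}$ by $dz_1,\dots,dz_N$, and obtain a basis $\omega_1,\dots,\omega_n$ of $\Omega^1_X$.

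\begin{definition}\label{Def:Chi}
The \emph{Jacobian matrix} $D(f)\in\GL_n(\OO(X))$ of $f\in\Aut(X)$ is given by $f^*\omega_i=\sum_j D(f)_{ij}\,\omega_j$. We define
$$\chi\colon\Aut(X)\to J,\qquad \chi(f)=\delta([D(f)]).$$
For $M\in\GL_N(\OO(X_0))$, we denote by $f_M$ the automorphism $(w,z)\mapsto (w,M(w)z)$ of $X_0\times\A^N$.
\end{definition}

\begin{proposition}\label{Prop:Chi}
The map $\chi$ is weakly regular. It restricts to a continuous homomorphism $\Aut^\circ(X)\to J$ that vanishes on $\overline{\Aut_{\alg}(X)}$. Moreover, $\chi(f_M)=\delta([M])$ for each $M\in\GL_N(\OO(X_0))$.
\end{proposition}
\begin{proof}
Let $\rho\colon T\to\Aut(X)$ be a morphism, where $T$ is smooth. To show that $\chi\circ\rho$ is a morphism, we can assume that $T$ is affine. Pull back the forms $\omega_i$ by the map $X\times T\to X$ that defines $\rho$, and take their images in $\Omega^1_{X\times T/T}$. This gives a matrix over $\OO(X\times T)$ whose restriction over $t$ is $D(\rho(t))$. It is invertible at each point, so it has a class $\alpha\in K_1(X\times T)$, and $\chi(\rho(t))=\delta(\alpha_t)$. By Lemma~\ref{Lem:Family}, $\chi$ is weakly regular.

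As $\chi(\id)=0$, the second assertion follows from Proposition~\ref{Prop:Rigidity}. Finally, $D(f_M)$ is block triangular, with the identity and $M$ as diagonal blocks, so $[D(f_M)]=[M]$.
\end{proof}

\section{Complements of cylinders}
In this section $p$ is as in Theorem~\ref{Thm:Cylinder}, and $c=y^2-p(x)$. The curve $C\subset\A^2$ of equation $c=0$ is smooth, of genus $\ge 1$, and has one place at infinity. We apply \S\ref{SubSec:Jacobian} with
$$X_0=U=\A^2\setminus C,\qquad X=U\times\A^N,\qquad N=n-2\ge 2,$$
and with the basis $dx,dy,dz_1,\dots,dz_N$.

\subsection{Existence of automorphisms with a given class}
\begin{lemma}\label{Lem:Matrices}
For $t=(x_0,y_0)\in C$, let
$$M_t=\begin{pmatrix} x-x_0 & -(y+y_0)\\[2pt] y-y_0 & -\dfrac{p(x)-p(x_0)}{x-x_0}\end{pmatrix}.$$
Then $M_t\in\GL_2(\OO(U))$ and $\delta([M_t])=-[t]$.
\end{lemma}
\begin{proof}
The entries are polynomials in $x,y,x_0,y_0$, and
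$$\det M_t=y^2-y_0^2-p(x)+p(x_0)=c.$$
So $M_t$ is invertible on $U$. Its cokernel $L$ over $\k[x,y]$ is killed by $c$, and is thus an $\OO(C)$-module.

The first column of $M_t$ vanishes only at $t$. At this point the second column is $(-2y_0,-p'(x_0))$, which is not zero since $C$ is smooth. Hence $M_t$ has rank exactly $1$ at each point of $C$, and $L$ is a line bundle on $C$. The row vector $(y_0-y,\ x-x_0)$ kills both columns modulo $c$. It therefore defines a surjection from $L$ onto the ideal of $t$ in $\OO(C)$. A surjection between line bundles is an isomorphism, so $L\simeq\OO_C(-t)$. We conclude by (K3).
\end{proof}

\begin{corollary}\label{Cor:Surjective}
The homomorphism $\chi\colon\Aut^\circ(X)\to J$ is surjective.
\end{corollary}
\begin{proof}
We view $M_t$ in $\GL_N(\OO(U))$ by adding an identity block, and fix $t_0\in C$. The morphism
$$\rho\colon C\to\Aut(X),\qquad t\mapsto f_{M_tM_{t_0}^{-1}},$$
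sends $t_0$ to the identity, so its image lies in $\Aut^\circ(X)$. By Proposition~\ref{Prop:Chi} and Lemma~\ref{Lem:Matrices} we have $\chi(\rho(t))=[t_0]-[t]$, and these classes generate $J$.
\end{proof}

\subsection{Degeneration to the linear part}
To find the kernel of $\chi$, we first restrict the shape of the elements of $\Aut^\circ(X)$.

\begin{lemma}\label{Lem:OverU}
Each $f\in\Aut^\circ(X)$ satisfies $f^*x=x$ and $f^*y=y$, and $\det D(f)$ is constant.
\end{lemma}
\begin{proof}
Choose a variety $T$ and a morphism $\rho\colon T\to\Aut(X)$ whose image contains $f$ and $\id$. Each unit on $X\times T$ is the product of a unit on $X$ and a unit on $T$ \cite{Ros61}. Comparing with the identity, we find units $\lambda,\mu$ on $T$ such that
$$\rho(t)^*c=\lambda(t)\,c,\qquad \det D(\rho(t))=\mu(t).$$
This gives the last assertion.

The critical values of $c\colon X\to\k^*$ are the numbers $-p(\xi)$ with $p'(\xi)=0$. They form a non-empty finite subset of $\k^*$, stable under multiplication by each $\lambda(t)$. So $\lambda$ takes finitely many values, and hence $\lambda=1$.

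Let $a\in\k^*$ be a non-critical value, and let $C_a\subset U$ be the curve $c=a$. It is smooth, affine and of positive genus, so it has finitely many automorphisms, and each morphism $\A^N\to C_a$ is constant. The automorphism $\rho(t)$ preserves $C_a\times\A^N$, and thus induces an automorphism of $C_a$. For a fixed point $q\in C_a\times\A^N$, the projection of $\rho(t)(q)$ to $C_a$ then takes finitely many values as $t$ varies, and is therefore constant. Such points $q$ are dense in $X$, so $\rho(t)$ fixes $x$ and $y$.
\end{proof}

The degeneration in the next proof is the one classically used to show that $\Aut(\A^n)$ is connected (see \cite{FK18}).

\begin{lemma}\label{Lem:LinearPart}
For each $f\in\Aut^\circ(X)$, there is $M\in\SL_N(\OO(U))$ such that $f\equiv f_M$ modulo $\overline{\Aut_{\alg}(X)}$.
\end{lemma}
\begin{proof}
By Lemma~\ref{Lem:OverU}, we can write
$$f(w,z)=(w,\ b(w)+M(w)z+\text{terms of degree}\ge 2\text{ in }z),$$
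where $w\in U$ and $\det M\in\k^*$. The translation $(w,z)\mapsto(w,z+b(w))$ belongs to the flow of a locally nilpotent vector field. The maps that multiply $z_1$ by a constant form a torus. Composing $f$ with such maps, we can assume that $b=0$ and $\det M=1$.

Let $h_\lambda(w,z)=(w,\lambda z)$. The family $\rho(\lambda)=h_\lambda^{-1}\circ f\circ h_\lambda$ extends to a morphism $\rho\colon\A^1\to\Aut(X)$ with $\rho(0)=f_M$. For $\lambda\not=0$, the element
$$\rho(\lambda)\circ f^{-1}=h_\lambda^{-1}\circ(f\circ h_\lambda\circ f^{-1})$$
is a product of elements of two tori, so it lies in $\Aut_{\alg}(X)$. Hence $f_M\circ f^{-1}=\rho(0)\circ f^{-1}$ lies in the closure of this group.
\end{proof}

\begin{proposition}\label{Prop:Kernel}
If $N\ge 4$, the kernel of $\chi\colon\Aut^\circ(X)\to J$ is $\overline{\Aut_{\alg}(X)}$.
\end{proposition}
\begin{proof}
One inclusion is given by Proposition~\ref{Prop:Chi}. For the other, by Lemma~\ref{Lem:LinearPart} it suffices to show that $f_M\in\Aut_{\alg}(X)$ when $M\in\SL_N(\OO(U))$ and $\delta([M])=0$.

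Rank and determinant give an isomorphism $K_0(C)\simeq\Z\oplus\Pic(C)$. As $\delta([M])=0$, we get $\partial[M]=r[\OO_C]=\partial[c^r]$ for some $r\in\Z$. By (K2) and the equality $K_1(\A^2)=\k^*$, we have $[M]=[\nu c^r]$ in $K_1(U)$ for some $\nu\in\k^*$. Taking determinants gives $\nu c^r=1$, so the class of $M$ is trivial.

We now use the stability theorem of Bass and Vaserstein \cite{Vas69}: over a commutative Noetherian ring of dimension $d$, a matrix of size $N\ge d+2$ with trivial class in $K_1$ is a product of elementary matrices of size $N$. It applies to $M$, since $\dim U=2$. For an elementary matrix $E$, the map $f_E$ belongs to the flow of a locally nilpotent vector field. So $f_M\in\Aut_{\alg}(X)$.
\end{proof}

This completes the study of the first family of varieties.
\begin{proof}[Proof of Theorem~$\ref{Thm:Cylinder}$]
The homomorphism is given by Proposition~\ref{Prop:Chi}, and is surjective by Corollary~\ref{Cor:Surjective}. For $n=N+2\ge 6$, its kernel is given by Proposition~\ref{Prop:Kernel}.
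\end{proof}

\subsection{An example}
\begin{example}
Let $p=x^3+1$ and $n=4$. The points $t_0=(-1,0)$ and $t=(0,1)$ of the elliptic curve $\overline{C}$ have order $2$ and $3$, so $[t_0]-[t]$ has order $6$. The matrix
$$M=M_tM_{t_0}^{-1}=\begin{pmatrix} x&-y-1\\ y-1&-x^2\end{pmatrix}\begin{pmatrix} x+1&-y\\ y&-x^2+x-1\end{pmatrix}^{-1}$$
thus defines an automorphism $f_M$ of $\A^4\setminus\{y^2=x^3+1\}$ that has Jacobian determinant $1$ and lies in the neutral component. None of $f_M,\dots,(f_M)^5$ lies in $\overline{\Aut_{\alg}(X)}$.
\end{example}

\begin{remark}\label{Rem:NotMorphism}
The homomorphism $\chi$ is not a morphism of ind-varieties. By Lemma~\ref{Lem:OverU}, each element of $\Lie\Aut(X)$ has the form $\sum g_i\partial_i$ with $\sum\partial_i(g_i)\in\k$. By Lemma~\ref{Lem:Vertical}, it is the sum of a multiple of $z_1\partial_1$ and of locally nilpotent fields. So $\Lie\Aut(X)$ is spanned by the Lie algebras of the algebraic subgroups. If $\chi$ were a morphism on $\Aut^\circ(X)$, its differential would then vanish at the identity, and by translation at each point. This is impossible, as $\chi(\rho(t))=[t_0]-[t]$ for the family $\rho$ of Corollary~\ref{Cor:Surjective}.
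\end{remark}

\section{Flexible hypersurfaces}
\subsection{Construction of the varieties}
We return to an arbitrary curve $C\subset\A^m$ as in Notation~\ref{Not:Curve}, and assume that $m\ge 3$. We replace $U$ by an affine variety using Jouanolou's device \cite{Jou73}, with equations chosen so that the result is flexible. For $e\in\k^m$, we write $\partial_e$ for the derivative on $\A^m$ in the direction $e$.

\begin{lemma}\label{Lem:Generators}
There are generators $c_1,\dots,c_r$ of the ideal of $C$ and vectors $e_1,\dots,e_r\in\k^m$ such that:
\begin{enumerate}[$(1)$]
\item $\partial_{e_j}(c_j)=0$ for each $j$;
\item for each $u\in U$, the vectors $e_j$ with $c_j(u)\not=0$ span $\k^m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $u\in U$. The projection from $u$ sends the closure of $C$ in $\p^m$ onto a closed subset $\Gamma$ of the hyperplane at infinity, of dimension $\le 1$, which contains the points at infinity of $C$. As $m\ge 3$, there is a basis of $\k^m$ made of vectors whose directions are not in $\Gamma$.

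Let $e$ be one of these vectors and let $\pi\colon\A^m\to\A^{m-1}$ be the linear projection along $e$. It is finite on $C$, so $\pi(C)$ is closed, and $\pi(u)\notin\pi(C)$. There is thus a polynomial in the ideal of $C$ that is killed by $\partial_e$ and does not vanish at $u$.

We obtain $m$ pairs $(c_j,e_j)$ that satisfy $(1)$, and satisfy $(2)$ on a neighbourhood of $u$. Finitely many such neighbourhoods cover $U$. We take all the corresponding pairs, and add generators of the ideal of $C$, with $e_j=0$.
\end{proof}

\begin{notation}
With $c_1,\dots,c_r$ as in Lemma~\ref{Lem:Generators}, we write
$$S=\Big\{(u,v)\in\A^m\times\A^r\ \Big|\ \sum_{i=1}^r c_i(u)v_i=1\Big\},\qquad X_0=S\times\A^1.$$
\end{notation}

\begin{lemma}\label{Lem:X0}
The projection $X_0\to U$ is an affine bundle. The affine hypersurface $X_0$ is smooth, rational, factorial and flexible. Its units are constant and $\Omega^1_{X_0}$ is free.
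\end{lemma}
\begin{proof}
The image of $S\to\A^m$ is $U$, and over the open set $c_i\not=0$ the equation can be solved for $v_i$. So $S\to U$ is an affine bundle, and so is $X_0\to U$. Hence $X_0$ is smooth and rational, with the same units and the same Picard group as $U$. These are $\k^*$ and $0$, since $C$ has codimension $\ge 2$.

The conormal bundle of $S$ in $\A^{m+r}$ is trivial, and the conormal sequence splits because $S$ is affine. So $\Omega^1_S\oplus\OO_S$ is free, and therefore so is $\Omega^1_{X_0}$.

It remains to see that $S$ is flexible. The vector fields
$$c_i\frac{\partial}{\partial v_j}-c_j\frac{\partial}{\partial v_i}\qquad\text{and}\qquad \theta_j=c_j\partial_{e_j}-\Big(\sum_{i\not=j}\partial_{e_j}(c_i)\,v_i\Big)\frac{\partial}{\partial v_j}$$
kill $\sum c_iv_i$. Those of the first kind are locally nilpotent and span the tangent spaces to the fibres of $S\to U$. As $\partial_{e_j}(c_j)=0$, the field $\theta_j$ is locally nilpotent on the subring generated by the coordinates other than $v_j$. It sends $v_j$ into this subring, so it is locally nilpotent. Its value at $(u,v)$ projects to $c_j(u)e_j$, and these vectors span $\k^m$.
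\end{proof}

For $N\ge 2$, we set $W=X_0\times\A^N$ and $\omega=\omega_1\wedge\dots\wedge\omega_n$, with the basis of \S\ref{SubSec:Jacobian}. The hypersurface $W$ is again smooth, rational, factorial and flexible, with constant units. The subgroup $\Aut(W,\omega)$, given by $\det D(f)=1$, is closed, and we write $G=\Aut(W,\omega)^\circ$. The units on $W\times\A^1$ are constant, so each $\Ga$-action preserves $\omega$. Hence $\overline{\SAut(W)}$ is a closed connected normal subgroup of $G$.

\begin{proposition}\label{Prop:SurjectiveG}
If $N$ is large enough, then $\chi(G)=J$.
\end{proposition}
\begin{proof}
Let $\alpha\in K_1(X_0\times C)$ be given by Lemma~\ref{Lem:Universal}. As $X_0\times C$ is affine, for each large $N$ the class $\alpha$ is represented by a matrix $P\in\GL_N(\OO(X_0\times C))$. Its restrictions $P_t$ satisfy $\delta([P_t])=[t]$.

The units of $X_0$ being constant, $\det P$ is a unit on $C$. We divide the first row of $P$ by it. This changes each $[P_t]$ by the class of a constant, so it does not change $\delta([P_t])$. We can thus assume that $\det P=1$.

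Fix $t_0\in C$. The automorphisms $f_{P_tP_{t_0}^{-1}}$ preserve $\omega$ and form a family that is parametrised by $C$ and contains the identity. So they lie in $G$. By Proposition~\ref{Prop:Chi}, their images under $\chi$ are the classes $[t]-[t_0]$, which generate $J$.
\end{proof}

\subsection{The Lie algebra}
Let $\mathfrak{s}$ be the Lie algebra of the vector fields $\xi$ on $W$ whose divergence $\dv\xi$ with respect to $\omega$ is zero. It contains the locally nilpotent fields.

We view the vector fields of $X_0$ as fields on $W$ that kill the $z_i$. Each vector field on $W$ is then uniquely the sum of a \emph{horizontal} part, which is an $\OO(W)$-linear combination of fields of $X_0$, and a \emph{vertical} part $\sum g_i\partial_i$. The divergence of the latter is $\sum\partial_i(g_i)$. The next proof follows the usual arguments for the volume density property of a product (compare \cite{Var01}).

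\begin{lemma}\label{Lem:Generated}
The Lie algebra $\mathfrak{s}$ is generated by the locally nilpotent vector fields. Consequently, $\Lie\overline{\SAut(W)}=\Lie G=\mathfrak{s}$.
\end{lemma}
\begin{proof}
Let $\mathfrak{l}\subset\mathfrak{s}$ be the subalgebra generated by these fields, and let $\xi\in\mathfrak{s}$. As $X_0$ is flexible, its module of vector fields is generated by locally nilpotent ones. The horizontal part of $\xi$ is thus a sum of terms $\varphi z^a\theta$, where $\varphi\in\OO(X_0)$, $z^a=z_1^{a_1}\cdots z_N^{a_N}$, and $\theta$ is a locally nilpotent field on $X_0$. The fields $\varphi\partial_1$ and $z_1z^a\theta$ are locally nilpotent, and
$$[\varphi\partial_1,\ z_1z^a\theta]=(a_1+1)\,\varphi z^a\theta-z_1z^a\theta(\varphi)\,\partial_1.$$
After subtracting an element of $\mathfrak{l}$, we can therefore assume that $\xi$ is vertical. Then $\xi\in\mathfrak{l}$ by Lemma~\ref{Lem:Vertical}, so $\mathfrak{l}=\mathfrak{s}$.

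Evaluating the equation $\det D(f)=1$ on $\k[\varepsilon]$-points gives $\Lie G\subset\mathfrak{s}$. The second assertion follows from the inclusions $\mathfrak{l}\subset\Lie\overline{\SAut(W)}\subset\Lie G$.
\end{proof}

\begin{lemma}\label{Lem:Simple}
The Lie algebra $\mathfrak{s}$ is simple.
\end{lemma}
\begin{proof}
Let $I\subset\mathfrak{s}$ be a non-zero ideal. For each $i$, we write
$$\mathfrak{a}_i=\{g\in\OO(X_0)\mid g\partial_i\in I\}.$$

$(a)$ We show that some $\mathfrak{a}_j$ is non-zero. The bracket with $\partial_i$ differentiates a vector field with respect to $z_i$. So $I$ contains a non-zero field $\xi=\theta+\sum g_i\partial_i$, where $\theta$ is a field on $X_0$ and $g_i\in\OO(X_0)$. If $\theta\not=0$, we choose $\varphi\in\OO(X_0)$ with $\theta(\varphi)\not=0$, and use $[\xi,\varphi\partial_1]=\theta(\varphi)\partial_1$. If $\theta=0$, we choose $i$ with $g_i\not=0$ and $j\not=i$, and use $[\xi,z_i\partial_j]=g_i\partial_j$.

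$(b)$ We show that $\partial_1\in I$. For $i\not=j$ and $g,\varphi\in\OO(X_0)$, we have
$$[g\partial_i,\ \varphi z_i\partial_j]=g\varphi\,\partial_j.$$
Hence all the $\mathfrak{a}_i$ are equal to the same non-zero ideal $\mathfrak{a}$ of $\OO(X_0)$. This ideal is stable under each locally nilpotent field $\theta$ of $X_0$, because $[\theta,g\partial_1]=\theta(g)\partial_1$.

Suppose that $\mathfrak{a}$ vanishes at a point $w\in X_0$, and take $g\in\mathfrak{a}$ with minimal order of vanishing at $w$. The locally nilpotent fields span the tangent space at $w$, so one of them lowers this order, which is a contradiction. So $1\in\mathfrak{a}$.

$(c)$ It remains to see that $[\partial_1,\mathfrak{s}]=\mathfrak{s}$. Let $\xi\in\mathfrak{s}$. Integrating with respect to $z_1$, we find a vector field $\eta$ with $[\partial_1,\eta]=\xi$. Then $\partial_1(\dv\eta)=\dv\xi=0$. There is thus a function $h$, independent of $z_1$, with $\partial_2(h)=\dv\eta$. The field $\eta-h\partial_2$ belongs to $\mathfrak{s}$, and $[\partial_1,\eta-h\partial_2]=\xi$.
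\end{proof}

All the ingredients of the second theorem are now in place.
\begin{proof}[Proof of Theorem~$\ref{Thm:Flexible}$]
Each abelian variety over an infinite field is a quotient of a Jacobian variety \cite[Theorem 10.1]{Mil86b}. We choose a curve $\overline{C}$ of genus $\ge 1$ and a surjective homomorphism $q\colon J\to A$ from its Jacobian variety. We embed $C=\overline{C}\setminus\{\infty\}$ in some $\A^m$ with $m\ge 3$, and take $W=X_0\times\A^N$ with $N\ge 2$ large. The properties of $W$ come from Lemma~\ref{Lem:X0}.

Assertion $(1)$ is given by Lemmas~\ref{Lem:Generated} and~\ref{Lem:Simple}. Assertion $(2)$ holds for $q\circ\chi$, by Propositions~\ref{Prop:Chi} and~\ref{Prop:SurjectiveG}. If $A\not=0$, the non-trivial closed normal subgroup $\overline{\SAut(W)}$ lies in the kernel of the surjection $G\to A$, and is therefore a proper subgroup of $G$.
\end{proof}

\end{document}
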